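\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}

\begin{document}

\title{Existence and quantized singular rays of $(-1)$-homogeneous solutions of stationary Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $(-1)$-homogeneous solutions of the stationary Navier-Stokes equations in dimension three, assuming neither symmetry nor smallness. We prove that every $(-3)$-homogeneous force which is Lipschitz on $\bS^2$ admits a solution that is regular outside finitely many rays. Each of these rays is a line sink of flux exactly $8\pi$, possibly with circulation, on which no transverse force acts. The same rays account for all loss of compactness: any sequence of regular solutions with forces bounded in the Lipschitz norm has a subsequence converging to a solution of this kind. The main tool is an a priori estimate that holds for all regular solutions, although these form a noncompact set. As an application to the unforced equations, we construct solutions with logarithmic singularities on any balanced family of rays of total strength less than $32\pi$. This constant is the exact threshold in the axisymmetric case.
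\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the stationary Navier-Stokes equations in $\R^3\setminus\{0\}$,
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
&-\Delta u+(u\cdot\nabla)u+\nabla p=g,\\
&\dive u=0,
\end{aligned}
\right.
\end{equation}
for a velocity $u$, a pressure $p$ and an external force $g$. A solution is unchanged by the natural scaling when $u$, $p$ and $g$ are homogeneous of degrees $-1$, $-2$ and $-3$. It is then called a $(-1)$-homogeneous solution. All solutions and forces below have this homogeneity, and we identify them with their restrictions to the unit sphere $\bS^2$. A solution is \emph{regular} on an open set $\Omega\subset\bS^2$ if $(u,p)\in C^2(\Omega)\times C^1(\Omega)$. It is then smooth wherever $g$ is. In spherical coordinates $(r,\theta,\phi)$ we write $u=u_re_r+u_\theta e_\theta+u_\phi e_\phi$.

Landau \cite{Landau} found a family of explicit axisymmetric solutions with $g=0$, which describe jets issuing from the origin. \v{S}ver\'ak showed that there are no other nontrivial regular solutions.

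\begin{theorem}[\cite{Sverak}]\label{thm:A}
If $g=0$, every nonzero $(-1)$-homogeneous solution of (\ref{eq:NS}) that is regular on $\bS^2$ is a Landau solution.
\end{theorem}

Li, Li and Yan proposed to study solutions with finitely many singular points on $\bS^2$, that is, with finitely many singular rays. In the axisymmetric case they obtained large families of them \cite{LLY1,LLY2,LLY3}. Near a singular point $P$ these solutions grow either like $|\ln\dist(x,P)|$ (Type 2) or at least like $1/\dist(x,P)$ (Type 3), and the flux into the ray can be any real number. In \cite{LLY5} they proved, without symmetry, that singularities of size $o(|\ln\dist(x,P)|)$ are removable. They also used Liouville's formula to construct Type 3 solutions with singular points in arbitrary positions. Local axisymmetric solutions of Type 2 were classified by Yan \cite{Yan}.

The existence problem for general forces has recently been settled in all higher dimensions. This is due to Shi \cite{Shi} for $n=4$, to Bang, Gui, Liu, Wang and Xie \cite{BGLWX} for $4\le n\le16$, and to Gui, Liu, Wang and Xie \cite{GLWX} and Ma \cite{Ma} in general.

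\begin{theorem}[\cite{Shi,BGLWX,GLWX,Ma}]\label{thm:B}
Let $n\ge4$. For every $(-3)$-homogeneous force that is Lipschitz on $\bS^{n-1}$, the stationary Navier-Stokes equations have a $(-1)$-homogeneous solution in $C^2(\R^n\setminus\{0\})$.
\end{theorem}

Theorem \ref{thm:B} is false for $n=3$. Conservation of momentum requires $\int_{\bS^2}g=0$. Even under this condition, regular axisymmetric solutions can cease to exist at a finite size of the force, see \cite{Shi} and Example \ref{ex:1}. Such a loss of existence was discovered by Goldshtik \cite{G}, see also Serrin \cite{Serrin}. Goldshtik and Shtern \cite{GS} related it, for axisymmetric flows, to the formation of an infinitely thin jet. The existence results known to us in dimension three assume either smallness, as in \cite{DI}, or axial symmetry, as in \cite{Shi,WXZ}.

A basic difficulty is that the force does not control any norm of $u$ that implies regularity. Already for $g=0$, as the strength of a Landau jet tends to infinity, the solution converges to
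\begin{equation}\label{eq:uinf}
u_\infty=-\frac{2(1+\cos\theta)}{\sin\theta}\,e_\theta-2e_r\quad\textrm{on }\bS^2,
\end{equation}
which has a singular ray. This ray is a sink of flux $8\pi$ per unit length, the classical entrainment rate of a slender laminar jet \cite{Schneider}.

Two questions arise. What replaces Theorem \ref{thm:B} in dimension three? Which of the many possible singular rays can be formed by regular solutions? One kind of singularity answers both. We call $P\in\bS^2$ a \emph{jet point} of $u$ if, in spherical coordinates with north pole $P$,
\begin{equation}\label{eq:jet}
u=\frac{-4e_\theta+\Gamma e_\phi}{\sin\theta}+Ae_r+o(1)\quad\textrm{as }x\to P\textrm{ on }\bS^2,
\end{equation}
where the constants $\Gamma$ and $A$ satisfy
\begin{equation}\label{eq:lambda}
\lambda(P):=\pi(8A+16-\Gamma^2)\ge0.
\end{equation}
Throughout the paper $\Lambda:=1+\|g\|_{\Lip(\bS^2)}$, where the Lipschitz norm includes the supremum norm. Our main results are the next two theorems.

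\begin{thm}\label{thm:1}
For every $g\in\Lip(\bS^2;\R^3)$ there exist an integer $m\ge0$, points $P_1,\dots,P_m\in\bS^2$, and a $(-1)$-homogeneous solution of (\ref{eq:NS}) that is regular on $\bS^2\setminus\{P_1,\dots,P_m\}$ and has a jet point at each $P_j$. Moreover, $m\le C\Lambda^2$ with an absolute constant $C$, and
\begin{equation}\label{eq:balance}
\sum_{j=1}^m\lambda(P_j)P_j=\int_{\bS^2}g.
\end{equation}
\end{thm}

If $(u,p)$ is regular on all of $\bS^2$, the point force that it requires at the origin is the momentum flux
\begin{equation}\label{eq:b}
b(u):=\int_{\bS^2}\big(u_ru+(p+2u_r)e_r\big).
\end{equation}
It is nonzero for every Landau solution, see \cite[Chapter 8]{Tsai}.

\begin{thm}\label{thm:2}
{\rm (i)} There is an absolute constant $C$ such that every $(-1)$-homogeneous solution of (\ref{eq:NS}) that is regular on $\bS^2$ satisfies
\[
\|u_r\|_{L^1(\bS^2)}\le C\Lambda^2,\qquad \|u\|_{L^1(\bS^2)}+\|(\nabla\times u)\cdot e_r\|_{L^1(\bS^2)}\le C\Lambda^3.
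\]

{\rm (ii)} Let $(u_k,p_k)$ be such solutions, with forces $g_k$ bounded in $\Lip(\bS^2)$. Along a subsequence, $g_k\to g$ uniformly, and there are distinct points $P_1,\dots,P_m$, $m\ge0$, such that $(u_k,p_k)$ converges in $C^2_{loc}\times C^1_{loc}$ on $\bS^2\setminus\{P_1,\dots,P_m\}$ to a solution $(u,p)$ with force $g$. Each $P_j$ is a jet point of $u$ with $\lambda(P_j)=0$, and
\[
u_k\cdot e_r\rightharpoonup u\cdot e_r+8\pi\sum_{j=1}^m\delta_{P_j}\quad\textrm{as measures on }\bS^2.
\]
If $b(u_k)$ is bounded, then either $m=0$ or the origin lies in the convex hull of $P_1,\dots,P_m$.
\end{thm}

\begin{rmk}
The singular rays are not data of the problem. Their flux is always $8\pi$, which is the case $\tau=4$ in the notation of \cite{LLY5}. The expansion (\ref{eq:jet}) has no tangential term of order one, and this imposes two conditions for the two coordinates of each $P_j$. By Lemma \ref{lem:local}, these conditions say that no transverse force acts on the ray. The number $\lambda(P_j)$ is the rate at which the ray absorbs radial momentum.
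\end{rmk}

When two jet points can be ruled out, we obtain regular solutions with an arbitrary point force.

\begin{thm}\label{thm:3}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $g\in\Lip(\bS^2;\R^3)$ satisfy $\int_{\bS^2}g=0$ and one of the conditions

{\rm (i)} $\|g\|_{\Lip(\bS^2)}\le\epsilon_0$;

{\rm (ii)} $g=g_re_r$ and $\frac1{4\pi}\int_{\bS^2}g_r-\min_{\bS^2}g_r<8$.

\noindent Then for every $b_0\in\R^3$ there is a $(-1)$-homogeneous solution of (\ref{eq:NS}), regular on $\bS^2$, with $b(u)=b_0$.
\end{thm}

Condition (ii) allows the force to concentrate on rays. This yields solutions of the unforced equations at the borderline of the removable singularity theorem of \cite{LLY5}.

\begin{thm}\label{thm:4}
Let $Q_1,\dots,Q_n\in\bS^2$ be distinct, and let $a_1,\dots,a_n>0$ satisfy
\[
\sum_{j=1}^na_jQ_j=0,\qquad\sum_{j=1}^na_j<32\pi.
\]
Then for every $b_0\in\R^3$ there is a $(-1)$-homogeneous solution $(u,p)\in C^\infty(\bS^2\setminus\{Q_1,\dots,Q_n\})$ of (\ref{eq:NS}) with $g=0$ and $b(u)=b_0$, such that
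\[
u+\sum_{j=1}^n\frac{a_j}{2\pi}\ln|x-Q_j|\;e_r\quad\textrm{extends continuously to }\bS^2.
\]
\end{thm}

\begin{rmk}
Let $n=2$, so that $Q_2=-Q_1$ and $a_1=a_2$. By \cite{LLY2} and \cite[Section 3]{LLY5}, where $c_3=-a_1/4\pi$, an axisymmetric solution with these singularities exists if and only if $a_1+a_2<32\pi$. Thus Theorem \ref{thm:4} reaches the axisymmetric threshold for every balanced configuration. Even for $n=2$, the solutions are not axisymmetric unless $b_0$ is parallel to $Q_1$.
\end{rmk}

The main new ingredient is Lemma \ref{lem:apriori}. \v{S}ver\'ak's proof of Theorem \ref{thm:A} shows that the radial vorticity vanishes and that a certain Bernoulli function is constant, and this reduces the problem to Liouville's equation. No such reduction is available for a general force. We show instead that the Bernoulli function, corrected by a suitable function of the radial velocity and the radial vorticity, satisfies a coercive elliptic inequality. Maximum principles for the head pressure are also central in \cite{FR,BGLWX}, where the arguments use $n\ge4$. Theorem \ref{thm:2} is an analogue of the theorems of Brezis and Merle \cite{BM} and of Li and Shafrir \cite{LS} for Liouville type equations, and we follow the usual scheme of selecting bubbles and estimating necks. Theorem \ref{thm:1} is obtained by adding a friction term to the equations and letting it tend to zero.

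Section \ref{sec:2} contains the a priori estimate and Section \ref{sec:3} the blow-up analysis. Theorems \ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:4}, and Theorems \ref{thm:3} and \ref{thm:4} in Section \ref{sec:5}. Section \ref{sec:6} discusses the formation of jet points and gives an explicit example.

\section{An a priori estimate}\label{sec:2}

From now on $\nabla$, $\dive$ and $\Delta$ act on $\bS^2$, or in a plane chart when one is in use. The three-dimensional curl is written $\nabla\times$. For a tangent field $a$, let $Ja=e_r\times a$ and $\curl a=-\dive(Ja)$. Write $u=v+fe_r$ and $g=g_T+g_re_r$ with $v$ and $g_T$ tangent to $\bS^2$, and set
\[
\omega=\curl v,\qquad w=f+2,\qquad B=p+\tfrac12|v|^2-f,\qquad L=-\Delta+v\cdot\nabla.
\]
We use the notation $f_\pm=\max\{\pm f,0\}$. On $\bS^2$ we have $\nabla\times u=\omega e_r-J\nabla f$ and
\[
\nabla\times(\nabla\times u)=-J\nabla\omega-\nabla f-(\Delta f)e_r,\qquad(\nabla\times u)\times u=\omega Jv-f\nabla f+(v\cdot\nabla f)e_r.
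\]
Hence, as in \cite{Sverak}, the system (\ref{eq:NS}) is equivalent to
\begin{align}
\dive v&=-f,\label{eq:div}\\
\nabla B+J(\omega v-\nabla\omega)&=g_T,\label{eq:tan}\\
\dive(wv-\nabla w)&=2B+g_r.\label{eq:rad}
\end{align}
In particular $\int_{\bS^2}f=0$ and $\int_{\bS^2}w=8\pi$. Equation (\ref{eq:rad}) can be written as $Lf=f^2+2f+2B+g_r$. The curl of (\ref{eq:tan}) is $\dive(\omega v-\nabla\omega)=\curl g_T$. We also combine the divergence of (\ref{eq:tan}) with its scalar product with $v$. This gives
\begin{equation}\label{eq:L}
L\omega=f\omega+\curl g_T,\qquad LB=-\omega^2+v\cdot g_T-\dive g_T.
\end{equation}
For a regular solution with Lipschitz force, $\omega$ and $B$ lie in $W^{2,s}_{loc}$ for all $s<\infty$, and (\ref{eq:L}) holds almost everywhere. By the strong maximum principle, for a solution regular on $\bS^2$,
\begin{equation}\label{eq:irrot}
g_T=0\quad\Longrightarrow\quad B\textrm{ is constant and }\omega=0.
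\end{equation}

Let $\Omega\subset\bS^2$ be a smooth domain with outer normal $\nu$, and define
\begin{equation}\label{eq:Phi}
\Phi(\Omega):=\int_{\partial\Omega}\Big((v\cdot\nu)v-\tfrac12|v|^2\nu+(B+f)\nu-\omega J\nu+(fv\cdot\nu-\partial_\nu f)e_r\Big)\in\R^3.
\end{equation}
Suppose the solution is regular near $\overline\Omega$, and integrate (\ref{eq:NS}) over $\{1<|x|<2,\ x/|x|\in\Omega\}$. The contributions of the two spherical caps cancel by homogeneity, so
\begin{equation}\label{eq:mom}
\Phi(\Omega)=\int_\Omega g.
\end{equation}

For use in the existence proof, we establish the estimate for a family of equations that contains (\ref{eq:rad}) as the case $t=1$, $\epsilon=0$.

\begin{lem}\label{lem:apriori}
Let $t,\epsilon\in[0,1]$. Suppose $(u,p)\in C^2(\bS^2)\times C^1(\bS^2)$ satisfies (\ref{eq:div}), (\ref{eq:tan}) and
\begin{equation}\label{eq:reg}
Lf=f^2+2tf+2B+g_r-\epsilon f_+^2.
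\end{equation}
Then there is a function $R>0$ on $\bS^2$ such that
\begin{equation}\label{eq:point}
W:=f+2\sqrt R\ge0,\qquad\omega^2\le2RW,
\end{equation}
and, with an absolute constant $C$,
\begin{equation}\label{eq:apriori}
\int_{\bS^2}\big(R+|B|+\epsilon f_+^2\big)\le C\Lambda^4,\qquad\|f\|_{L^1}\le C\Lambda^2,\qquad\|\omega\|_{L^1}+\|v\|_{L^{3/2}}\le C\Lambda^3.
\end{equation}
\end{lem}

\begin{proof}
(1) The function
\[
F(\omega,R)=\frac{1+\omega^2}{2R}-2\sqrt R
\]
is convex on $\R\times(0,\infty)$. It satisfies $F_R<0$, and it decreases from $+\infty$ to $-\infty$ in $R$. So the equation $F(\omega,R)=f$ defines $R>0$ as a smooth function of $(f,\omega)$. With this choice $2RW=1+\omega^2$, and (\ref{eq:point}) holds. Set
\[
Z=B+R,\qquad\gamma=\frac{2R}{W+\sqrt R}.
\]
Then $F_\omega=\omega/R$ and $F_R=-2/\gamma$. By convexity, $Lf\le F_\omega L\omega+F_RLR$. We substitute (\ref{eq:L}) and (\ref{eq:reg}), and use
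\[
\frac{\omega^2}R=2W-\frac1R,\qquad2fW-f^2=W^2-4R,\qquad\epsilon f_+^2\le W^2,\qquad B=Z-R.
\]
The result is
\[
\frac2\gamma LR\le2W^2-2R-2Z-\Big(2t+\frac1R\Big)f-g_r+\frac\omega R\curl g_T.
\]
Since $\omega^2=2RW-1$, the second equation in (\ref{eq:L}) reads
\[
\frac2\gamma LB=-2W^2-2W\sqrt R+\frac2\gamma(1+v\cdot g_T-\dive g_T).
\]
When we add these, the terms in $W^2$ cancel. As $\gamma(R+W\sqrt R)=2R^{3/2}$, we obtain
\[
LZ+\gamma Z+2R^{3/2}\le\frac\gamma2\Big[\Big(2+\frac1R\Big)f_-+|g_r|+\frac{|\omega|}R|\curl g_T|\Big]+1+v\cdot g_T-\dive g_T.
\]
By (\ref{eq:point}),
\[
\frac\gamma2\le\sqrt R,\qquad f_-\le2\sqrt R,\qquad\frac{\gamma|\omega|}{2R}\le\frac{\sqrt{2RW}}{W+\sqrt R}\le R^{1/4}.
\]
So the right side is at most $4R+C\Lambda(R^{1/2}+R^{1/4}+1+|v|)$. Young's inequality now gives
\begin{equation}\label{eq:Z}
LZ+\gamma Z\le C\Lambda(\Lambda^{1/2}+|v|).
\end{equation}

(2) We claim that
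\begin{equation}\label{eq:coercive}
\gamma+\frac f2\ge\frac1{12}.
\end{equation}
This is clear if $f\ge1$. If $f\le1$, then $1/(2R)\le W\le1+2\sqrt R$. Hence $R\ge1/4$ and $\gamma=2R/(f+3\sqrt R)\ge1/5$, which settles the case $0\le f\le1$. If $f<0$, the identity
\[
2R-\tfrac89|f|\big(3\sqrt R-|f|\big)=2\big(\sqrt R-\tfrac23|f|\big)^2
\]
shows that $\gamma\ge\frac89|f|$. Thus $\gamma+f/2\ge\frac7{16}\gamma\ge\frac7{80}$, and the claim follows.

Let $M=\Lambda^{1/2}+\|v\|_{L^{3/2}}$ and $K=\Lambda M$. For $l\ge0$, multiply (\ref{eq:Z}) by $Z_l=(Z-l)_+$ and integrate. By (\ref{eq:div}), $\int Z_l\,v\cdot\nabla Z=\frac12\int fZ_l^2$. Therefore
\[
\int_{\bS^2}|\nabla Z_l|^2+\Big(\gamma+\frac f2\Big)Z_l^2\le CK\|Z_l\|_{L^3}\le CK\|Z_l\|_{L^{12}}\,|\{Z>l\}|^{1/4}.
\]
By (\ref{eq:coercive}) and the Sobolev inequality, $\|Z_l\|_{L^{12}}\le CK|\{Z>l\}|^{1/4}$. Hence
\[
|\{Z>l'\}|\le\Big(\frac{CK}{l'-l}\Big)^{12}|\{Z>l\}|^3\quad\textrm{for }l'>l\ge0.
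\]
Iterating along the levels $l_i=C'K(1-2^{-i})$, with $C'$ large, we conclude that
\begin{equation}\label{eq:Zsup}
B+R\le CK\quad\textrm{on }\bS^2.
\end{equation}

(3) Since $\int Lf=\int f^2$ and $\int f=0$, integration of (\ref{eq:reg}) gives
\begin{equation}\label{eq:meanB}
2\int_{\bS^2}B=\epsilon\int_{\bS^2}f_+^2-\int_{\bS^2}g_r.
\end{equation}
Together with (\ref{eq:Zsup}), this implies $\int(R+|B|+\epsilon f_+^2)\le CK$. Consequently
\[
\int W=2\int\sqrt R\le CK^{1/2},\qquad\int|f|\le CK^{1/2},\qquad\int|\omega|\le\Big(2\int R\int W\Big)^{1/2}\le CK^{3/4}.
\]
The Hodge decomposition on $\bS^2$ gives $\|v\|_{L^{3/2}}\le C(\|f\|_{L^1}+\|\omega\|_{L^1})$. Thus $M\le C(\Lambda M)^{3/4}$, so that $M\le C\Lambda^3$ and $K\le C\Lambda^4$. This proves (\ref{eq:apriori}).
\end{proof}

\section{Blow-up analysis}\label{sec:3}

In this section $(u_k,p_k)$ are solutions of (\ref{eq:NS}), regular on $\bS^2$, with Lipschitz forces $g_k$. We assume that there are functions $R_k\ge0$ for which (\ref{eq:point}) holds and
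\begin{equation}\label{eq:H}
\|(g_k)_T\|_{\Lip}+\|(g_k)_r\|_{L^1}+\|B_k\|_{L^1}+\|R_k\|_{L^1}\le C.
\end{equation}
Constants may depend on the sequence but not on $k$, and we often omit the index $k$. For every measurable $E\subset\bS^2$, (\ref{eq:point}) implies
\begin{equation}\label{eq:E}
\int_Ew_-\le C|E|^{1/2},\qquad\int_E|\omega|\le C\Big(\int_E|w|+|E|^{1/2}\Big)^{1/2}.
\end{equation}
Since $\int w=8\pi$, both $q:=w+i\omega$ and $v$ are bounded in $L^1(\bS^2)$.

By the chart centered at a point we mean $z=2\tan(\theta/2)e^{i\phi}\in\C$, with that point as north pole. The metric is $\mu|dz|^2$, where $\mu=(1+|z|^2/4)^{-2}$. Let $D_r=\{|z|<r\}$, and let $V=V_1+iV_2$ consist of the components of the $1$-form dual to $v$. In terms of Euclidean operators,
\begin{equation}\label{eq:flat}
2\partial_{\bar z}\overline V=-\mu(q-2),\qquad\dive(qV-\nabla q)=H:=\mu(2B+g_r+i\curl g_T).
\end{equation}
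In the second equation $V$ is regarded as a real vector field, and $\curl g_T$ is the function on $\bS^2$ defined earlier. Equation (\ref{eq:tan}) keeps its form in the chart. The function $H$ is bounded in $L^1$. By the first equation in (\ref{eq:flat}),
\begin{equation}\label{eq:BS}
\overline V(z)=-\frac1{2\pi}\int_{D_1}\frac{\mu(y)q(y)}{z-y}\,dy+V^0(z),\qquad\|V^0\|_{C^1(D_{1/2})}\le C,
\end{equation}
where $dy$ is area measure.

\begin{lem}\label{lem:lin}
Let $\Omega'\Subset\Omega\subset\R^2$ be bounded open sets. Suppose $|V|\le C_0$ and $\dive(qV-\nabla q)=H$ in $\Omega$. Then, for $1<s<2$,
\[
\|q\|_{W^{1,s}(\Omega')}\le C\big(\|q\|_{L^1(\Omega)}+\|H\|_{L^1(\Omega)}\big),
\]
where $C$ depends only on $s,C_0,\Omega',\Omega$. The same holds for all $s<\infty$ if $\|H\|_{L^1}$ is replaced by $\|H\|_{L^2}$.
\end{lem}

\begin{proof}
Apply interior estimates to $\Delta q=\dive(qV)-H$ on a decreasing sequence of domains. The bound on $qV$ in $L^1$ gives a bound on $q$ in $L^s$ for $s<2$, and this gives a bound in $W^{1,s}$. Then $qV$ is bounded in every $L^s$, and one more step proves the last assertion.
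\end{proof}

We will rescale as follows. Given charts with arbitrary centers and numbers $s_k\to0$, put
\[
\hat V_k(z)=s_kV_k(s_kz),\qquad(\hat q_k,\hat B_k,\hat f_k)(z)=s_k^2(q_k,B_k,f_k)(s_kz).
\]
Then $\dive(\hat q_k\hat V_k-\nabla\hat q_k)=O(s_k^2)$ in $L^1$. Along a subsequence, $\hat q_k$ converges vaguely to a finite complex measure $\hat q$ on $\C$. By (\ref{eq:BS}), $\hat V_k\to\hat V$ in distributions, where
\begin{equation}\label{eq:BSlim}
\overline{\hat V}(z)=-\frac1{2\pi}\int_\C\frac{d\hat q(y)}{z-y}.
\end{equation}
Suppose that $\hat V_k$ is locally bounded in an open set $\Omega$. By Lemma \ref{lem:lin} and (\ref{eq:flat}), $\hat q_k$ converges in $L^3_{loc}(\Omega)$ and $\hat V_k$ converges locally uniformly in $\Omega$. The limit $\hat q=\hat w+i\hat\omega$ solves
\begin{equation}\label{eq:limit}
\dive(\hat q\hat V-\nabla\hat q)=0
\end{equation}
in $\Omega$, and it is smooth there by bootstrapping. By (\ref{eq:E}), $\hat w\ge0$, and $\hat\omega$ vanishes in $\Omega$ if $\hat w$ does.

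\begin{lem}\label{lem:bubble}
Let $\hat q=\hat w+i\hat\omega\in C^\infty(\C)\cap L^1(\C)$ and $\hat V\in L^\infty(\C)$ satisfy (\ref{eq:BSlim}) and (\ref{eq:limit}) in $\C$. If $\hat w\ge0$ and $\hat w\not\equiv0$, then $\int_\C\hat w=8\pi$.
\end{lem}

\begin{proof}
Choose $\beta\in\R$ so that $\eta=\hat\omega-\beta\hat w$ has integral zero. By Kato's inequality, $\Delta|\eta|-\dive(|\eta|\hat V)$ is a nonnegative measure. Its integral against a cutoff function $\chi(z/T)$ is $O(1/T)$, so it vanishes. Thus $|\eta|$ is a nonnegative solution of (\ref{eq:limit}). It has a zero, so the strong maximum principle gives $\eta\equiv0$. Therefore
\[
\hat V(z)=-\frac{1-i\beta}{2\pi}\int_\C\frac{z-y}{|z-y|^2}\,\hat w(y)\,dy.
\]
We now use a symmetrization familiar from the Keller-Segel system \cite{SS}. Take $\zeta\in C_c^\infty(\C)$ with $\zeta=|z|^2$ near $0$, and test the equation for $\hat w$ with $\zeta_T=T^2\zeta(\cdot/T)$. This gives
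\[
\int\hat w\,\Delta\zeta_T=\frac1{4\pi}\iint\frac{[(1-i\beta)(z-y)]\cdot[\nabla\zeta_T(z)-\nabla\zeta_T(y)]}{|z-y|^2}\,\hat w(z)\hat w(y)\,dz\,dy.
\]
The second derivatives of $\zeta_T$ are uniformly bounded, and $\nabla\zeta_T(z)\to2z$ as $T\to\infty$. By dominated convergence, $4\int\hat w=\frac1{2\pi}(\int\hat w)^2$.
\end{proof}

\begin{lem}\label{lem:blowup}
Along a subsequence there are distinct points $P_1,\dots,P_m$, $m\ge0$, points $x_k^j\to P_j$, and real numbers $\Gamma_j$ with the following properties.

{\rm (i)} $|v_k|\le C/d_k$, where $d_k$ is the distance to $\{x_k^1,\dots,x_k^m\}$, and $d_k\equiv1$ if $m=0$.

{\rm (ii)} $q_k\rightharpoonup q+2\pi\sum_j(4+i\Gamma_j)\delta_{P_j}$ as measures, with $q\in L^1(\bS^2)$.

{\rm (iii)} If $m\ge1$, then $\|f_k\|_{L^2}\to\infty$. If in addition the origin is not in the convex hull of the $P_j$, then $|b(u_k)|\to\infty$.
\end{lem}

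\begin{proof}
(1) \emph{Selection of bubbles.} Suppose $x_k^1,\dots,x_k^{j-1}$ have been chosen, and define $d_k$ from these points. If $d_k|v_k|$ is bounded, we stop. Otherwise we pass to a subsequence along which its maximum tends to infinity. Let $x_k^j$ be a maximum point and $\delta_k^j=1/|v_k(x_k^j)|$. Then $d_k(x_k^j)/\delta_k^j\to\infty$, and $|v_k|\le2/\delta_k^j$ within distance $d_k(x_k^j)/2$ of $x_k^j$.

Rescale by $\delta_k^j$ in the chart centered at $x_k^j$. The limit satisfies $|\hat V|\le2$ in $\C$ and $|\hat V(0)|=1$. So $\hat q\not\equiv0$ by (\ref{eq:BSlim}), and hence $\hat w\not\equiv0$. By Lemma \ref{lem:bubble},
\begin{equation}\label{eq:mass}
\lim_{T\to\infty}\lim_{k\to\infty}\int_{D_{T\delta_k^j}}\mu q_k=2\pi c_j,\qquad c_j=4+i\Gamma_j,
\end{equation}
for some $\Gamma_j\in\R$. For $l<j$ we also have $\dist(x_k^j,x_k^l)/\delta_k^l\to\infty$. Otherwise $|v_k(x_k^j)|\le2/\delta_k^l$ along a subsequence, and $d_k|v_k|$ would be bounded at $x_k^j$. So for fixed $T$ and large $k$ the discs in (\ref{eq:mass}) are disjoint. Since $q_k$ is bounded in $L^1$, the process stops after finitely many steps, and (i) holds.

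If $m=0$, then (ii) follows from Lemma \ref{lem:lin}. Assume $m\ge1$. Let $s_k$ be the smallest distance between two of the points $x_k^j$, with $s_k=1$ if $m=1$.

(2) \emph{The necks carry no mass.} Fix $j$, use the chart centered at $x_k^j$, and write $\delta=\delta_k^j$. We claim that there are $r_0,T_0>0$ such that, for large $k$,
\begin{equation}\label{eq:neck}
\int_{D_r\setminus D_{T\delta}}|q_k|\le C\Big(\frac1T+r\Big)^{1/2}\quad\textrm{whenever }T\ge2T_0,\ \ T\delta<r\le r_k:=\min\Big\{r_0,\frac{s_k}{10}\Big\}.
\end{equation}
We take $r_0\le1/8$. By (i), $|z||V(z)|\le C$ in $D_{4r_k}$. For $|z|=\rho\le r_k$ we have
\begin{equation}\label{eq:circle}
\Big|z\overline V(z)+\frac1{2\pi}\int_{D_\rho}\mu q\Big|\le e(\rho):=C\int_{D_1}\min\Big\{\frac{|y|}\rho,\frac\rho{|y|}\Big\}|q(y)|\,dy+C\rho.
\end{equation}
Indeed, the regions $|y|<\rho/2$ and $|y|>2\rho$ in (\ref{eq:BS}) are estimated directly. By H\"older's inequality and Lemma \ref{lem:lin} at scale $\rho$, the remaining region contributes at most
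\[
C\rho^{4/3}\|q\|_{L^3(D_{2\rho}\setminus D_{\rho/2})}\le C\|q\|_{L^1(D_{4\rho}\setminus D_{\rho/4})}+C\rho^2.
\]
This proves (\ref{eq:circle}). Note that $e\le C$ and $\int_0^1e(\rho)\,d\rho/\rho\le C$.

By (\ref{eq:mass}) and (\ref{eq:E}), we can fix $T_0$ and $r_0$ so that $\int_{D_\rho}\mu w\ge6\pi$ for $T_0\delta\le\rho\le r_0$ and large $k$. The real part of (\ref{eq:circle}) then gives
\[
-C\le z\cdot V(z)\le-3+e(\rho)\quad\textrm{for }T_0\delta\le|z|=\rho\le r_k.
\]
Let $\langle\cdot\rangle$ denote the average over $|z|=\rho$. Integrating the equation for $w$ over $D_\rho$, we get
\[
\rho\frac d{d\rho}\langle w\rangle=\langle w\,z\cdot V\rangle+O(1)\le(e(\rho)-3)\langle w\rangle+C(\langle w_-\rangle+1).
\]
Since $w$ is bounded in $L^1$, there is $\rho_0\in(T_0\delta,2T_0\delta)$ with $\rho_0^2|\langle w\rangle(\rho_0)|\le C$. Gronwall's inequality gives
\[
\rho^3\langle w\rangle(\rho)\le C\delta+C\int_0^\rho\sigma^2\big(\langle w_-\rangle(\sigma)+1\big)\,d\sigma,\qquad\rho_0\le\rho\le r_k.
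\]
Divide by $\rho^2$ and integrate over $(T\delta,r)$. Using $|w|=w+2w_-$ and (\ref{eq:E}), we find
\[
\int_{D_r\setminus D_{T\delta}}|w|\le\frac CT+C\int_{D_r}(w_-+1)\le C\Big(\frac1T+r\Big).
\]
The second inequality in (\ref{eq:E}) now yields (\ref{eq:neck}).

(3) \emph{Bubbles do not cluster.} Suppose $s_k\to0$ along a subsequence. Rescale by $s_k$ in the chart centered at one point of a closest pair. We may assume that the images of the $x_k^j$ converge to points $z_j\in\C$ for $j$ in a set $I$, and tend to infinity for the other $j$. Then $|I|\ge2$, the $z_j$ are at mutual distance at least $1$, and $\delta_k^j/s_k\to0$ for $j\in I$.

By (\ref{eq:mass}) and (\ref{eq:neck}), $\hat q=2\pi c_j\delta_{z_j}$ in a neighborhood of $z_j$. By (i), $\hat V_k$ is locally bounded in $\Omega=\C\setminus\{z_j:j\in I\}$. So $\hat w$ is a nonnegative solution of (\ref{eq:limit}) in $\Omega$ which vanishes on an open set. It therefore vanishes in $\Omega$, and so does $\hat\omega$. Thus
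\[
\overline{\hat V}(z)=-\sum_{j\in I}\frac{c_j}{z-z_j}.
\]
By Lemma \ref{lem:lin}, $\hat q_k\to0$ in $W^{1,1}_{loc}(\Omega)$. By (\ref{eq:tan}) and (\ref{eq:H}), a subsequence of $\hat B_k$ converges in $W^{1,1}_{loc}(\Omega)$ to a constant.

Apply (\ref{eq:mom}) to the disc $\{|z-s_kz_j|<\sigma s_k\}$. Project the identity onto the tangent plane at the center of the chart, multiply by $s_k$, and average over $\sigma\in(1/4,1/2)$. The right side tends to zero. The projection of $e_r$ is $O(s_k)$, so the last term in (\ref{eq:Phi}) is bounded by the integral of $C(|\hat f_k|+|\nabla\hat f_k|)$ over a fixed annulus. It tends to zero, as do the terms $(B+f)\nu$ and $\omega J\nu$. What remains is
\[
\int_{|z-z_j|=\sigma}\Big((\hat V\cdot\nu)\hat V-\tfrac12|\hat V|^2\nu\Big)=0,
\]
where the integral does not depend on $\sigma$. In complex notation the integrand is $\frac12\hat V^2\bar\nu$. So the square of $\overline{\hat V}$ has zero residue at $z_j$, that is,
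\[
\sum_{l\in I\setminus\{j\}}\frac{c_jc_l}{z_j-z_l}=0,\qquad j\in I.
\]
As for equilibria of point vortices, we multiply by $z_j$ and sum over $j$. With $G=\sum_{j\in I}\Gamma_j$, we obtain
\[
0=\Big(\sum_{j\in I}c_j\Big)^2-\sum_{j\in I}c_j^2=16|I|(|I|-1)+\sum_{j\in I}\Gamma_j^2-G^2+8i(|I|-1)G.
\]
The imaginary part forces $G=0$, and then the real part is positive. This is a contradiction.

Hence $s_k$ is bounded below, and we may assume that the $x_k^j$ converge to distinct points $P_j$. Away from these points a subsequence of $q_k$ converges in $L^2_{loc}$, by Lemma \ref{lem:lin}. Assertion (ii) follows from (\ref{eq:mass}) and (\ref{eq:neck}).

(4) \emph{Proof of} (iii). By (\ref{eq:mass}) and the Cauchy-Schwarz inequality, $\|f_k\|_{L^2}\ge1/(C\delta_k^1)$. Since $|v_k|\le\min\{1/\delta_k^1,C/d_k\}$, we have $\|v_k\|_{L^2}^2\le C|\ln\delta_k^1|$. If the origin is not in the convex hull of the $P_j$, there is $\xi\in\R^3$ with $\xi\cdot P_j>1$ for all $j$. By (\ref{eq:b}),
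\begin{equation}\label{eq:b2}
b(u)=\int_{\bS^2}\Big(\big(f^2+3f+B-\tfrac12|v|^2\big)e_r+fv\Big).
\end{equation}
As $f_k$ is bounded in $L^2$ away from the $P_j$, it follows that
\[
\xi\cdot b(u_k)\ge\tfrac12\|f_k\|_{L^2}^2-C\|v_k\|_{L^2}^2-C\to\infty.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:4}

We first record that a bound on $v$ is enough for regularity.

\begin{lem}\label{lem:boot}
In the setting of Lemma \ref{lem:apriori}, suppose $|v|\le C_0$ in an open set $\Omega\subset\bS^2$. Then for compact $\Omega'\subset\Omega$ and $0<\alpha<1$, the norm of $(u,p)$ in $C^{2,\alpha}(\Omega')\times C^{1,\alpha}(\Omega')$ is bounded in terms of $C_0,\Lambda,\alpha,\Omega'$ and $\Omega$.
\end{lem}

\begin{proof}
Equation (\ref{eq:reg}) is (\ref{eq:rad}) with the radial force
\begin{equation}\label{eq:effective}
g_r+2(t-1)f-\epsilon f_+^2,
\end{equation}
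which is bounded in $L^1$ by (\ref{eq:apriori}). By Lemma \ref{lem:lin}, $q$ is locally bounded in $L^s$, and $\omega$ in $W^{1,s}$, for every $s<\infty$. Then (\ref{eq:tan}) bounds $B$ in $W^{1,s}$, and Lemma \ref{lem:lin} bounds $w$ in $W^{1,s}$. So $v$ is locally bounded in $C^{1,\alpha}$. The $W^{2,s}$ estimates for (\ref{eq:L}), and the Schauder estimates for (\ref{eq:reg}) and for the div-curl system, finish the proof.
\end{proof}

Next we determine the behavior of a limit near a concentration point.

\begin{lem}\label{lem:local}
Let $g$ be Lipschitz, and let $(u,p)$ be a regular solution in a punctured neighborhood of $P$. Suppose that, in the chart centered at $P$, the functions $q$ and $B$ are integrable near $0$, $|z||V|$ is bounded, and
\begin{equation}\label{eq:atom}
2\partial_{\bar z}\overline V=-\mu(q-2)-2\pi(4+i\Gamma)\delta_0.
\end{equation}
Then there are $A\in\R$ and a tangent vector $\xi$ at $P$ such that, as $\theta=\dist(x,P)\to0$,
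\begin{equation}\label{eq:exp}
v=\frac{-4e_\theta+\Gamma e_\phi}{\sin\theta}+\xi+o(1),\quad f=A+o(1),\quad\nabla f=o(\theta^{-1}),\quad|\omega|+|B|=O(\theta^{-1/4}).
\end{equation}
Moreover, if $\Omega_\theta$ is the geodesic disc of radius $\theta$ about $P$, then
\begin{equation}\label{eq:force}
\lim_{\theta\to0}\Phi(\Omega_\theta)=2\pi(-4\xi+\Gamma J\xi)-\pi(8A+16-\Gamma^2)P.
\end{equation}
\end{lem}

\begin{proof}
(1) Let $\rho=|z|$ and $c=4+i\Gamma$. By (\ref{eq:atom}), $\overline V+c/z$ has a representation of the form (\ref{eq:BS}) on a small disc. The proof of (\ref{eq:circle}) uses the equation for $q$ only on annuli, so it applies to $\overline V+c/z$. Now $e(\rho)\to0$ by dominated convergence. Hence $z\overline V\to-c$, and in particular $z\cdot V\to-4$.

Rescale the annuli $\{\rho/4<|y|<4\rho\}$ to unit size as in Section \ref{sec:3}. The rescaled $q$ and $B$ tend to zero in $L^1$ as $\rho\to0$. Apply in turn Lemma \ref{lem:lin} to $\omega$, equation (\ref{eq:tan}) to $B$, and Lemma \ref{lem:lin} to $w$. We find that all three tend to zero in $W^{1,4}_{loc}$. So $q=o(\rho^{-2})$.

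(2) Let $L_0=-\Delta+V\cdot\nabla$ and $L_1=L_0-\mu f$, so that $L_1q=H$. By step (1), for $i=0,1$,
\begin{equation}\label{eq:barrier}
L_i\rho^{-a}=\big(4a-a^2+o(1)\big)\rho^{-a-2}.
\end{equation}
For $0<a<4$, the function $\rho^{-a}$ is thus a positive strict supersolution near $0$. So the comparison principle holds for $L_1$ on small annuli. Compare $\pm\omega$ with $C\rho^{-1/4}+\eta\rho^{-2}$ and let $\eta\to0^+$. This gives $\omega=O(\rho^{-1/4})$. Interior estimates give $\nabla\omega=O(\rho^{-5/4})$, and integration of (\ref{eq:tan}) gives $B=O(\rho^{-1/4})$. The same comparison now yields $w=O(\rho^{-1/4})$. In particular $q\in L^4$, so $\overline V+c/z$ is continuous at $0$. This is the expansion of $v$ in (\ref{eq:exp}).

(3) By (\ref{eq:barrier}) with $a=1$, the following maximum principle holds for small $r$:
\begin{equation}\label{eq:mp}
L_0h\le0\textrm{ in }D_r\setminus\{0\},\quad h=o(\rho^{-1})\quad\Longrightarrow\quad\sup_{D_r\setminus\{0\}}h=\max_{\partial D_r}h.
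\end{equation}
We have $L_0w=O(\rho^{-1/2})$ and $L_0\rho=-(5+o(1))/\rho$. So (\ref{eq:mp}) applies to $h=\pm w+\rho$. It follows that $w$ is bounded, and that $\max_{\partial D_r}w$ and $\min_{\partial D_r}w$ have limits $w^*$ and $w_*$ as $r\to0$.

For any $r_i\to0$, a subsequence of $w(r_iz)$ converges in $C^1_{loc}(\C\setminus\{0\})$. The limit solves $-\Delta h+V_\infty\cdot\nabla h=0$ with $\overline{V_\infty}=-c/z$. Its maximum on every circle about $0$ is $w^*$, and its minimum is $w_*$. By the strong maximum principle it is constant. Hence $w^*=w_*$ and $\rho\nabla w\to0$, which completes the proof of (\ref{eq:exp}).

(4) Insert (\ref{eq:exp}) into (\ref{eq:Phi}), with $\nu=e_\theta$. The terms $(B+f)\nu-\omega J\nu$ contribute $o(1)$, and the last term contributes $-8\pi AP+o(1)$. Finally,
\[
(v\cdot\nu)v-\tfrac12|v|^2\nu=\frac{(8-\Gamma^2/2)e_\theta-4\Gamma e_\phi}{\sin^2\theta}+\frac{-4\xi+\Gamma J\xi+o(1)}{\sin\theta}.
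\]
Since $\int_{\partial\Omega_\theta}e_\theta=-2\pi\sin^2\theta\,P$ and $\int_{\partial\Omega_\theta}e_\phi=0$, we obtain (\ref{eq:force}).
\end{proof}

\begin{lem}\label{lem:conv}
Let $g_k$ be bounded in $\Lip(\bS^2)$, with $g_k\to g$ uniformly. Let $\epsilon_k\in[0,1]$ with $\epsilon_k\to0$. Suppose $(u_k,p_k)$ is regular on $\bS^2$ and solves (\ref{eq:NS}) with the force $g_k-\epsilon_k(f_k)_+^2e_r$. Then Lemma \ref{lem:blowup} applies. Along a subsequence, $(u_k,p_k)$ converges in $C^2_{loc}\times C^1_{loc}$ away from the points $P_j$ to a solution with force $g$. Each $P_j$ is a jet point of the limit at which (\ref{eq:exp}) holds, and
\[
\epsilon_k(f_k)_+^2\rightharpoonup\sum_j\lambda(P_j)\delta_{P_j}.
\]
\end{lem}

\begin{proof}
Lemma \ref{lem:apriori} with $t=1$ gives (\ref{eq:point}) and (\ref{eq:H}). Convergence away from the $P_j$ follows from Lemma \ref{lem:blowup}(i) and Lemma \ref{lem:boot}. The functions $\epsilon_k(f_k)_+^2$ are bounded in $L^1$ and tend to zero locally uniformly away from the $P_j$. So a subsequence converges to $\sum_j\lambda_j\delta_{P_j}$, with $\lambda_j\ge0$.

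By Lemma \ref{lem:blowup}(i), $v_k\to v$ in $L^1(\bS^2)$. Together with Lemma \ref{lem:blowup}(ii) and Fatou's lemma, this shows that the limit satisfies the hypotheses of Lemma \ref{lem:local} at each $P_j$. Passing to the limit in (\ref{eq:mom}), we get
\[
\Phi(\Omega_\theta)=\int_{\Omega_\theta}g-\lambda_jP_j
\]
for small discs $\Omega_\theta$ about $P_j$. Let $\theta\to0$ and compare with (\ref{eq:force}). The tangential component gives $-4\xi+\Gamma_jJ\xi=0$, so $\xi=0$. The radial component gives $\pi(8A+16-\Gamma_j^2)=\lambda_j\ge0$. These are (\ref{eq:jet}) and (\ref{eq:lambda}).
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:2}}: Part (i) is Lemma \ref{lem:apriori} with $t=1$ and $\epsilon=0$. Part (ii) follows from Lemma \ref{lem:conv} with $\epsilon_k=0$ and from Lemma \ref{lem:blowup}(ii),(iii). \qed

\medskip

\noindent\emph{Proof of Theorem \ref{thm:1}}: Fix $\epsilon\in(0,1]$. We first solve (\ref{eq:NS}) on $\bS^2$ with the force $g-\epsilon f_+^2e_r$.

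Let $X$ be the space of $C^{1,1/2}$ tangent fields on $\bS^2$. Given $v\in X$ and $t\in[0,1]$, set $f=-\dive v$ and $\omega=\curl v$. By the Hodge decomposition there are unique $B,\tilde\omega\in C^{1,1/2}$ with
\begin{equation}\label{eq:T1}
\nabla B-J\nabla\tilde\omega=tg_T-\omega Jv,\qquad\int\tilde\omega=0,\qquad2\int B=\int(\epsilon f_+^2-tg_r).
\end{equation}
By the choice of $\int B$, there is a unique $\tilde f\in C^{1,1/2}$ with
\begin{equation}\label{eq:T2}
-\Delta\tilde f=2tf+2B+tg_r-\epsilon f_+^2-\dive(fv),\qquad\int\tilde f=0.
\end{equation}
Let $\mathcal T_t(v)\in C^{2,1/2}$ be the tangent field with divergence $-\tilde f$ and curl $\tilde\omega$. Then $\mathcal T:[0,1]\times X\to X$ is continuous and compact. Its fixed points are the regular solutions of (\ref{eq:div}), (\ref{eq:tan}) and (\ref{eq:reg}), with $tg$ in place of $g$.

The set of fixed points is bounded in $X$. Indeed, by Lemma \ref{lem:apriori} and (\ref{eq:effective}), any sequence of fixed points satisfies the assumptions of Section \ref{sec:3}. It is also bounded in $L^2$ in the component $f$, because $\epsilon$ is fixed and $f_-^2\le4R$. So $m=0$ in Lemma \ref{lem:blowup}, and Lemma \ref{lem:boot} bounds a subsequence in $X$.

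Let $v$ be a fixed point with $t=0$. As in (\ref{eq:irrot}), $\omega=0$ and $B$ is constant. By (\ref{eq:meanB}), $B\ge0$. Then $Lf=f^2-\epsilon f_+^2+2B\ge0$, so $f$ is constant. Hence $f=0$ and $v=0$. Since $\|\mathcal T_0(v)\|_X\le C\|v\|_X^2$, this fixed point has Leray-Schauder index $1$. By homotopy invariance, $\mathcal T_1$ has a fixed point.

Now let $\epsilon=\epsilon_k\to0$ and apply Lemma \ref{lem:conv}. The limit is the required solution. By (\ref{eq:apriori}) and Lemma \ref{lem:blowup}(ii), $8\pi m\le C\Lambda^2$. Identity (\ref{eq:mom}) with $\Omega=\bS^2$ gives $\int\epsilon_k(f_k)_+^2e_r=\int g$, and (\ref{eq:balance}) follows. \qed

\section{Proof of Theorems \ref{thm:3} and \ref{thm:4}}\label{sec:5}

\begin{lem}\label{lem:nojet}
In the setting of Section \ref{sec:3}, suppose that $b(u_k)$ is bounded and $\sup_k\int_{\bS^2}(w_k)_-<8\pi$. Then $v_k$ is bounded in $L^\infty(\bS^2)$.
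\end{lem}

\begin{proof}
Apply Lemma \ref{lem:blowup} to an arbitrary subsequence. Since $\int w_k=8\pi$, we have $8\pi m\le\sup_k\int(w_k)_+<16\pi$. So $m\le1$. The case $m=1$ is excluded by Lemma \ref{lem:blowup}(iii).
\end{proof}

\begin{lem}\label{lem:small}
If $g=0$ in Theorem \ref{thm:2}(ii), then the limit satisfies $\omega=0$ and $w\ge0$. Consequently there is $\epsilon_0>0$ such that every solution regular on $\bS^2$ with $\|g\|_{\Lip}\le\epsilon_0$ satisfies $\int_{\bS^2}w_-\le4\pi$.
\end{lem}

\begin{proof}
The limit satisfies $LB=-\omega^2\le0$. By (\ref{eq:exp}) and (\ref{eq:mp}), $B$ attains its supremum at a regular point. So $B$ is constant and $\omega=0$. Integrate (\ref{eq:rad}) outside small discs about the $P_j$, and let the discs shrink. By (\ref{eq:exp}) and $\lambda(P_j)=0$,
\[
8\pi B=8\pi\sum_jw(P_j),\qquad w(P_j)=\Gamma_j^2/8\ge0.
\]
Thus $B\ge0$. If $w$ had a negative minimum, it would be attained at a regular point, and there $0\ge Lw=w(w-2)+2B>0$. Hence $w\ge0$.

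The functions $(w_k)_-$ are bounded in $L^2$ and tend to zero almost everywhere, so $\int(w_k)_-\to0$. The last assertion follows by contradiction.
\end{proof}

For radial forces there is an explicit bound. Let $g=g_re_r$ and $\bar g=\frac1{4\pi}\int g_r$. By (\ref{eq:irrot}) and (\ref{eq:meanB}), a solution regular on $\bS^2$ has $\omega=0$ and $2B=-\bar g$. So $Lw=w(w-2)+g_r-\bar g$. Evaluating at a minimum point of $w$, we get
\begin{equation}\label{eq:lower}
w\ge1-\sqrt{1+\bar g-\min g_r}.
\end{equation}

\medskip

\noindent\emph{Proof of Theorem \ref{thm:3}}: Take $\epsilon_0$ from Lemma \ref{lem:small}. Consider all regular solutions with force $tg$ and $b(u)=tb_0$, where $t\in[0,1]$. The supremum of $\int w_-$ over these solutions is less than $8\pi$. This follows from Lemma \ref{lem:small} in case (i), and from (\ref{eq:lower}) in case (ii). By Lemmas \ref{lem:nojet} and \ref{lem:boot}, the corresponding fields $v$ are bounded in $X$.

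For $(v,\ell)\in X\times\R^3$, define $B$ and $\tilde\omega$ by (\ref{eq:T1}) with $\epsilon=0$, and replace (\ref{eq:T2}) by
\[
-\Delta\tilde f=2f+2B+tg_r+\ell\cdot x-\dive(fv),\qquad\int\tilde f=0.
\]
Let $\tilde v$ have divergence $-\tilde f$ and curl $\tilde\omega$, and let $b$ be computed from $v$ and $B$ by (\ref{eq:b2}). The map
\[
\mathcal S_t(v,\ell)=(\tilde v,\ \ell+b-tb_0)
\]
is continuous and compact. A fixed point is a regular solution with force $tg+(\ell\cdot x)e_r$ and $b(u)=tb_0$. By (\ref{eq:mom}) this force has integral zero, and $\int g=0$, so $\ell=0$. The fixed points are therefore the solutions considered above, and they form a bounded set.

For $t=0$, the only fixed point is $(0,0)$, by Theorem \ref{thm:A} and because Landau solutions have $b\ne0$. A fixed point of the derivative of $\mathcal S_0$ at $(0,0)$ satisfies
\[
\omega=0,\qquad-\Delta f-2f=\ell\cdot x,\qquad\int_{\bS^2}fe_r=0.
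\]
The kernel of $\Delta+2$ consists of the linear functions. So the second equation forces $\ell=0$ and $f$ linear, and the third gives $f=0$. Hence the index of $(0,0)$ is $\pm1$, and $\mathcal S_1$ has a fixed point. \qed

\medskip

\noindent\emph{Proof of Theorem \ref{thm:4}}: Let $\eta_k(x\cdot Q)\ge0$ be smooth rotationally symmetric approximations of $\delta_Q$, with integral $1$ and shrinking supports. Put $g_k=\sum_ja_j\eta_k(x\cdot Q_j)e_r$. By symmetry, $\int g_k$ is a multiple of $\sum_ja_jQ_j=0$. Also $(g_k)_r\ge0$, and its mean is $\bar a:=\frac1{4\pi}\sum_ja_j<8$.

By Theorem \ref{thm:3}(ii), there are regular solutions $(u_k,p_k)$ with force $g_k$ and $b(u_k)=b_0$. They satisfy $\omega_k=0$ and $2B_k=-\bar a$, and (\ref{eq:lower}) gives $w_k\ge1-\sqrt{1+\bar a}>-2$. So (\ref{eq:point}) and (\ref{eq:H}) hold with $R_k\equiv4$. By Lemma \ref{lem:nojet}, $v_k$ is bounded in $L^\infty$.

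By Lemma \ref{lem:lin}, along a subsequence $w_k\to w$ in $L^s$ for all $s<\infty$, and hence $v_k\to v$ uniformly. By (\ref{eq:b2}), the limit has $b(u)=b_0$. It satisfies $\dive v=2-w$, $\curl v=0$ and
\[
\dive(wv-\nabla w)=\sum_ja_j\delta_{Q_j}-\bar a.
\]
So it is a smooth solution of (\ref{eq:NS}) with $g=0$ away from the $Q_j$. Since $\Delta\ln|x-Q|=2\pi\delta_Q-\frac12$ on $\bS^2$,
\[
\Delta\Big(w+\sum_j\frac{a_j}{2\pi}\ln|x-Q_j|\Big)=\dive(wv).
\]
As $wv\in L^4$, the function in parentheses lies in $W^{1,4}(\bS^2)$ and is continuous. \qed

\section{Discussion on the formation of jet points}\label{sec:6}

Among all singular solutions of the unforced equations, including those in \cite{LLY1,LLY2,LLY3,LLY5}, only the rotations of (\ref{eq:uinf}) occur as limits in Theorem \ref{thm:2}. Indeed, by Lemma \ref{lem:small}, such a limit has $\omega=0$, $w\ge0$ and $\int w=8\pi(1-m)$. If $m\ge1$, this forces $m=1$ and $w\equiv0$, and then $\Gamma_1=0$. The divergence and curl of $v$ are now those of (\ref{eq:uinf}), so the two solutions coincide.

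With a nonzero force, several jet points can form while $b(u)$ stays bounded. The following example uses the classical reduction of axisymmetric solutions to a Riccati equation, as in \cite{GS,LLY2,Shi}.

\begin{example}\label{ex:1}
For $\kappa>0$, let $g=8\kappa^2(3x_3^2-1)e_r$ on $\bS^2$, so that $\int g=0$. A regular axisymmetric solution has $\omega=0$, $B=0$ and $u_\phi=0$. Put $y=\cos\theta$ and $U(y)=u_\theta\sin\theta$. Then $u_r=U'$ and $U(\pm1)=0$. Two integrations of (\ref{eq:rad}) give
\[
(1-y^2)U'+2yU+\tfrac12U^2=-2\kappa^2(1-y^2)^2.
\]
Write $U=2(1-y^2)\chi'/\chi$ with $\chi>0$ on $[-1,1]$. The equation becomes $\chi''+\kappa^2\chi=0$. So a regular axisymmetric solution exists if and only if $\kappa<\pi/2$. The choice $\chi=\cos\kappa y$ gives
\[
u_\theta=-2\kappa\sin\theta\,\tan(\kappa\cos\theta),
\]
and $b(u)=0$ by symmetry. As $\kappa\uparrow\pi/2$, these solutions converge to a solution with jet points at both poles, each with $\Gamma=0$ and $A=-2$. Thus the second alternative at the end of Theorem \ref{thm:2} does occur. Theorem \ref{thm:1} provides a solution for every $\kappa$, including those beyond this threshold.
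\end{example}

Jet points cannot be avoided in Theorem \ref{thm:1} when $\int_{\bS^2}g\ne0$. By Example \ref{ex:1}, they cannot always be avoided in the axisymmetric class even when $\int_{\bS^2}g=0$. We do not know whether every force with zero integral admits a regular solution when no symmetry is imposed.

\end{document}
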